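\documentclass[12pt,english]{smfart}
\usepackage{smfenum}
\usepackage{smfthm}
\usepackage{amssymb}

\newcommand{\Fp}{\mathbf{F}_p}
\newcommand{\Fq}{\mathbf{F}_q}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\GG}{\mathbf{G}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\Sy}{\mathcal{S}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\qq}{\mathfrak{q}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\cot@}{}
\newcommand{\hot}{\widehat{\otimes}}
\newcommand{\dcroc}[1]{[\![ #1 ]\!]}
\newcommand{\dpar}[1]{(\!( #1 )\!)}

\title{On the two-sided ideals of Iwasawa algebras in equal characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{16D25, 16S34, 20C20, 20E18, 20G25, 22E50}
\keywords{Iwasawa algebras, prime ideals, local function fields, modular representations}
\NumberTheoremsIn{subsection}

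\begin{document}

\begin{abstract}
Let $p$ be odd and let $G$ be a principal congruence subgroup of a split, simply connected, almost simple group over $\mathbf{F}_q(\!(t)\!)$. We prove that every nonzero closed two-sided ideal of the mod $p$ Iwasawa algebra of $G$ contains a power of the augmentation ideal of each root subgroup. We deduce a classification of all the closed prime ideals by highest weights.
\end{abstract}

\begin{altabstract}
Soient $p$ impair et $G$ un sous-groupe de congruence principal d'un groupe d\'eploy\'e, simplement connexe et presque simple sur $\mathbf{F}_q(\!(t)\!)$. Nous montrons que tout id\'eal bilat\`ere ferm\'e non nul de l'alg\`ebre d'Iwasawa de $G$ modulo $p$ contient une puissance de l'id\'eal d'augmentation de chaque sous-groupe radiciel. Nous en d\'eduisons la classification des id\'eaux premiers ferm\'es.
\end{altabstract}

\maketitle
\setcounter{tocdepth}{2}
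\tableofcontents

\section*{Introduction}

A basic problem about the completed group algebra $k\dcroc{H}$ of a compact group $H$ over a local field, with $k$ a field of the residue characteristic $p$, is to find its two-sided ideals. For $p$-adic Lie groups, this problem is set out in Ardakov and Brown's survey \cite{AB}. Ardakov, Wei and Zhang proved in \cite{AWZ} that if $H$ is open and torsion-free in $\SL_2(\mathbf{Z}_p)$, then the only primes are $0$ and the maximal ideal, and Ardakov treated nilpotent groups in \cite{Ar}. These proofs rely on the fact that $k\dcroc{H}$ is noetherian.

We consider the same problem over a local field of characteristic $p$. The algebra $k\dcroc{H}$ is then far from noetherian, and the answer has to be different. For instance, the inclusion of $\SL_2(\Fp\dcroc{t})$ in $\mathrm{M}_2(\Fp\dcroc{t})$ extends to the completed group algebra, and the kernel is a nonzero closed ideal of infinite codimension. Tensor products of such representations give many more ideals. To my knowledge, the closed primes had not been determined for any semisimple group, even $\SL_2$. We determine them for the congruence subgroups of all split, simply connected, almost simple groups when $p$ is odd.

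Here are the precise statements. Let $p$ be an odd prime and $q$ a power of $p$, let $\OO=\Fq\dcroc{t}$ and $F=\OO[1/t]$, and let $k$ be a finite extension of $\Fq$. Let $\GG$ be a split, simply connected, almost simple group over $\Fq$, with split maximal torus $\mathbf{T}$ and root subgroups $\mathbf{U}_\alpha$. Ideals are two-sided unless we say otherwise. Our main result is the following (theorem \ref{main}).

\begin{enonce*}{Theorem A}
Let $H$ be a compact open subgroup of $\GG(F)$ that meets the center trivially, for example any open pro-$p$ subgroup. If $I$ is a nonzero closed ideal of $k\dcroc{H}$, then there exists $M$ such that
\[ (x_1-1)(x_2-1)\cdots(x_M-1) \in I \]
for every root $\alpha$ and all $x_1,\hdots,x_M \in H \cap \mathbf{U}_\alpha(F)$.
\end{enonce*}

The same statement with $\Fp$ in place of $k$ follows by extending scalars.

Now fix $c \geq 1$, let $G=G_c$ be the kernel of $\GG(\OO) \to \GG(\OO/t^c)$, and let $\Lambda=k\dcroc{G}$. A choice of positive roots gives a decomposition $G=U^-TU$. We write $d(g)$ for the component of $g$ in $T$, and extend $d$ to a continuous linear map $\Lambda \to k\dcroc{T}$. Let
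\[ B_m = k \otimes_{\Fp} (\OO \hot_{\Fp} \cdots \hot_{\Fp} \OO) \qquad \text{($m \geq 0$ factors)}, \]
which is a finite product of power series rings in $m$ variables over $k$. A list $\lambda=(\lambda_1,\hdots,\lambda_m)$ of fundamental weights defines a homomorphism
\[ \ev_\lambda : k\dcroc{T} \to B_m, \qquad h \mapsto \lambda_1(h) \otimes \cdots \otimes \lambda_m(h). \]
We call a prime of $k\dcroc{T}$ \emph{dominant} if it is the inverse image of a prime of $B_m$ under some $\ev_\lambda$. The closed primes of $\Lambda$ are then described as follows (theorem \ref{primes}).

\begin{enonce*}{Theorem B}
The map
\[ \pp \mapsto P(\pp)=\{ w \in \Lambda : d(\Lambda w \Lambda) \subset \pp \} \]
is a bijection from the dominant primes of $k\dcroc{T}$ to the nonzero closed primes of $\Lambda$. Each $P(\pp)$ is the annihilator of a finite dimensional absolutely irreducible representation of $G$ over an extension field of $k$.
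\end{enonce*}

In particular, the quotient of $\Lambda$ by a nonzero closed prime satisfies a polynomial identity. We also obtain the following consequences (corollaries \ref{faithful} and \ref{nomin}).

\begin{enonce*}{Theorem C}
If $H$ is as in theorem A, then $k\dcroc{H}$ is a prime ring, and it acts faithfully on every smooth $k$-linear representation of $\GG(F)$ on which $\GG(F)$ acts nontrivially. The ring $\Lambda$ has no minimal nonzero closed prime.
\end{enonce*}

The proof of theorem A takes place in the space $\CC=I^\perp$ of locally constant functions on $G$. We filter $\CC$ by iterated differences along unipotent subgroups, pass to the fixed vectors of a pro-$p$ group, and let the torus act on the leading terms. The leading terms of degree $m$ are multilinear forms, on which $k\dcroc{s_1,\hdots,s_m}$ acts, and one nonzero relation in one degree is enough to bound all degrees. We produce such a relation first for functions on $G/N$, where $N$ is a Heisenberg subgroup, and then for functions on $G$.

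Several of these ideas have earlier forms. Difference filtrations and the action of the torus on their leading terms are used in \S 1 of \cite{Be}, for the Borel subgroup of $\operatorname{GL}_2(\mathbf{Q}_p)$. The closest analogue of theorem A that I know of is due to Biswal and Sierra \cite{BS}: proper quotients of the enveloping algebra of a loop algebra in characteristic zero have polynomial growth. Theorem B is modelled on Duflo's theorem \cite{Du}, and the rings $B_m$ play the role that they have for the Weyl modules of \cite{CP}. Factorizations of multiplicative polynomial maps, like the one in \S\ref{polchar}, are studied in \cite{DTV}. None of these results is used below.

\section{Polynomial functions in characteristic $p$}

This chapter contains the elementary results on which the proof rests. If $Y$ is a profinite set, we write $C(Y)$ for the space of locally constant functions $Y \to k$, and we view its dual $k\dcroc{Y}$ as a space of measures. A subalgebra of $C(Y)$ that contains $1$ and separates points is equal to $C(Y)$.

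\subsection{Degrees and symbols}\label{symb}

Let $A$ be a free $\Fp\dcroc{t}$-module of finite rank. Let $f$ be a function on $A$, or on a coset of $A$, with values in an $\Fp$-vector space, and put $(\Delta_a f)(x)=f(x+a)-f(x)$. We say that $f$ has \emph{degree} $\leq m$ if it is killed by every product of $m+1$ operators $\Delta_a$. In this case $\Delta_{a_1}\cdots\Delta_{a_m} f$ is a constant $\Phi(a_1,\hdots,a_m)$, and we call $\Phi$ the symbol of $f$ in degree $m$.

The monomials with exponents $<p$ in the $\Fp$-coordinates of $A$ form a basis of $C(A)$. Those of total degree $\leq m$ span the functions of degree $\leq m$.

In general, a \emph{symbol of degree $m$} is a continuous symmetric $\Fp$-multilinear form $A^m \to k$ that vanishes whenever $p$ of its arguments are equal. The symbol of $f \in C(A)$ has these properties, since $\Delta_a^p=0$. A \emph{contraction} of a symbol is obtained by fixing some of its arguments. The ring $k\dcroc{s_1,\hdots,s_m}$ acts on the continuous multilinear forms $A^m \to k$, with $s_i$ multiplying the $i$-th argument by $t$.

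\begin{lemm}\label{bound}
For each $n$, let $\Sy_n$ be a set of symbols of degree $n$, and assume that the family $(\Sy_n)_n$ is stable under contraction. If for some $m \geq 1$ there is a nonzero $\delta \in k\dcroc{s_1,\hdots,s_m}$ that kills $\Sy_m$, then every element of $\Sy_M$ is zero for $M \gg 0$.
\end{lemm}

\begin{proof}
Order the monomials by total degree and then lexicographically. Let $s^a$ be the smallest monomial of $\delta$, let $|a|$ be its degree, and let $e_1,\hdots,e_r$ be a basis of $A$. If $\Phi \in \Sy_M$ is nonzero, choose $j_1,\hdots,j_M$ such that the linear form
\[ \phi : s_1^{n_1}\cdots s_M^{n_M} \mapsto \Phi(t^{n_1}e_{j_1},\hdots,t^{n_M}e_{j_M}) \]
is nonzero. By continuity it is nonzero on only finitely many monomials. Let $s^n$ be the largest one.

Suppose that there are indices $i_1<\cdots<i_m$ with $n_{i_1},\hdots,n_{i_m} \geq |a|$. Since $\delta$ kills the contractions of $\Phi$ of degree $m$, the form $\phi$ vanishes on
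\[ \delta(s_{i_1},\hdots,s_{i_m}) \cdot s^n / (s_{i_1}^{a_1}\cdots s_{i_m}^{a_m}). \]
The smallest monomial of this series is $s^n$, which contradicts the choice of $n$. Hence at most $m-1$ of the $n_i$ are $\geq |a|$. Each pair $(j_i,n_i)$ occurs at most $p-1$ times, so $M \leq m-1+(p-1)r|a|$.
\end{proof}

\subsection{A group ring}\label{grring}

Let $\Gamma = \Fp(t) \cap (1+t^{2c}\Fp\dcroc{t})$. This is a free abelian group of infinite rank, so $k[\Gamma]$ is a domain of infinite transcendence degree over $k$. We write its elements as $\rho=\sum_a \rho_a [a]$.

The coefficients of $a(s_1)\cdots a(s_m)$, viewed as functions of $a \in 1+t^{2c}\Fp\dcroc{t}$, span the functions of degree $\leq m$.

\begin{lemm}\label{dense}
If $\rho \in k[\Gamma]$ is nonzero and $e$ is a nonzero integer, then $\sum_a \rho_a\, a(s_1)^e \cdots a(s_m)^e \neq 0$ for $m \gg 0$.
\end{lemm}

\begin{proof}
The measure $\sum_a \rho_a [a^e]$ is nonzero, so it is nonzero on a function of some finite degree $m_0$. Any $m \geq m_0$ will do.
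\end{proof}

\begin{lemm}\label{trdeg}
For every $m$, there is a nonzero $\rho \in k[\Gamma]$ such that $\sum_a \rho_a f_1(a) f_2(a^{-1})=0$ for all $f_1,f_2 \in C(1+t^{2c}\Fp\dcroc{t})$ of degree $\leq m$.
\end{lemm}

\begin{proof}
The formula $[a] \mapsto \prod_{i=1}^m a(s_i)/a(s_i')$ defines a ring homomorphism from $k[\Gamma]$ to a field of rational functions in $2m$ variables. It is not injective, by comparison of transcendence degrees. Take $\rho$ in its kernel and expand in power series.
\end{proof}

\subsection{Separation of variables}\label{separ}

\begin{lemm}\label{vanish}
Let $Q$ be a power series over $k\dcroc{s_1,\hdots,s_m}$ in variables $X_{ij}$, with $1 \leq i \leq m$ and $1 \leq j \leq r$. If $Q$ vanishes at $X_{ij}=s_i^{N_j}$ for all $N_1,\hdots,N_r \geq c$, then $Q=0$.
\end{lemm}

\begin{proof}
By fixing $N_1,\hdots,N_{r-1}$ and using induction on $r$, we may assume that $r=1$. Write $Q=\sum_J Q_J X^J$. Give $k\dcroc{s_1,\hdots,s_m}$ a monomial valuation for which the $\val(s_i)$ are positive and linearly independent over $\mathbf{Q}$. If $Q \neq 0$, let $J_0$ minimize $\val(s^J)$ among the $J$ with $Q_J \neq 0$. There is an $\varepsilon>0$ such that $\val(s^J) \geq \val(s^{J_0})+\varepsilon$ for all the other such $J$. If $N\varepsilon>\val(Q_{J_0})$, then the term of index $J_0$ in $\sum_J Q_J s^{NJ}$ has smaller valuation than all the others, so the sum is nonzero.
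\end{proof}

If $\tau : \Fq \to k$ is an embedding and $a=\sum a_n t^n \in \OO$, let $a^\tau(s)=\sum \tau(a_n)s^n$. An \emph{analytic family} on a profinite set $Y$ is a map $b : Y \times (t^c\OO)^r \to \OO$ of the form $b(y,\xi)=\sum_J b_J(y)\xi^J$, where the $b_J : Y \to \OO$ are continuous.

\begin{coro}\label{indep}
Let $w \in k\dcroc{Y}$, let $b_1,\hdots,b_m$ be analytic families and let $\tau_1,\hdots,\tau_m$ be embeddings. If
\[ \int_Y \prod_{i=1}^m b_i(y,\xi_i)^{\tau_i}(s_i) \, dw(y) \]
vanishes whenever $\xi_1=\cdots=\xi_m$, then it vanishes for all $\xi_1,\hdots,\xi_m$.
\end{coro}

\begin{proof}
The integral is the value at $X_{ij}=\xi_{ij}^{\tau_i}(s_i)$ of a power series $Q$ that does not depend on the $\xi_i$. Take all the $\xi_i$ equal to $(t^{N_1},\hdots,t^{N_r})$ and apply lemma \ref{vanish}.
\end{proof}

\section{Closed ideals and root subgroups}

In this chapter we prove theorem A. Until proposition \ref{congr}, we fix a nonzero closed ideal $I$ of $\Lambda$. Its orthogonal $\CC \subset C(G)$ is stable under left and right translations. If $G'$ is a subgroup of $G$, then $\CC^{G'}$ denotes the functions of $\CC$ that are invariant under \emph{right} translation by $G'$.

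We use the standard commutation relations of Chevalley groups \cite{St}. In particular, if $x_\alpha$ parametrizes $\mathbf{U}_\alpha$, then
\begin{equation}\label{rankone}
x_\alpha(y)\,x_{-\alpha}(x) = x_{-\alpha}\Big(\frac{x}{1+xy}\Big)\, \alpha^\vee(1+xy)\, x_\alpha\Big(\frac{y}{1+xy}\Big).
\end{equation}
The root subgroups and the simple coroots give a bijection $(t^c\OO)^{\dim \GG} \to G$. In these coordinates the group law is given by power series over $\Fq$, and so is every rational function on $\GG$ over $\Fq$ that is regular at $1$. We write $U_\alpha = G \cap \mathbf{U}_\alpha(F)$.

\subsection{The Heisenberg subgroup}\label{heis}

Fix a long root $\theta$. The cocharacter $\theta^\vee$ gives a decomposition $G=N^-LN$, where $N^-$, $L$ and $N$ contain the $U_\alpha$ for which $\langle\alpha,\theta^\vee\rangle$ is negative, zero and positive respectively.

Assume first that $\GG$ has rank $\geq 2$, and let $\Psi$ be the set of roots $\beta$ with $\langle\beta,\theta^\vee\rangle=-1$. Let $V=\oplus_{\beta \in \Psi} V_\beta$ with $V_\beta=t^c\OO$, and let $Z=t^c\OO$. Since $p$ is odd, we can identify $N^-$ with $V \times Z$, with group law
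\[ (v,z)(v',z')=(v+v',\,z+z'+\omega(v,v')), \]
in such a way that $U_\beta=V_\beta \times \{0\}$ and $U_{-\theta}=\{0\}\times Z$. The form $\omega$ is alternating and $\OO$-bilinear, and $\omega(V_\beta,V_\gamma)=0$ unless $\beta+\gamma=-\theta$. Moreover $\omega \neq 0$, because the structure constant of such a pair is $\pm 1$ if $\beta$ is long, and $\pm 2$ in type $C$, where $\Psi$ has no long root.

If $\GG=\SL_2$, we set instead $\Psi=\{-\theta\}$, $V=N^-$ and $Z=0$.

For $u \in 1+t^c\Fp\dcroc{t}$, let $h_u=\theta^\vee(u^{-1})$, or $h_u=\theta^\vee(u^{-1/2})$ if $\GG=\SL_2$. This element centralizes $L$, normalizes $N$, and conjugates $(v,z)$ to $(uv,u^2z)$.

If $g \in G$, let $v(g)=(v_\beta(g))_\beta \in V$ be the first coordinate of the component of $g$ in $N^-$. For $w \in \Lambda$, let
\[ \mu_m(w)=\int_G v(g)^{\otimes m}\,dw(g) \in E_m = k \otimes_{\Fp} (V \hot_{\Fp} \cdots \hot_{\Fp} V). \]
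The module $E_m$ is free over $k\dcroc{s_1,\hdots,s_m}$, with one summand of rank $1$ for each list $(\beta_i,\tau_i)_{1 \leq i \leq m}$ of roots in $\Psi$ and embeddings. The corresponding component of $\mu_m(w)$ is $\int \prod_i v_{\beta_i}(g)^{\tau_i}(s_i)\,dw(g)$.

\begin{lemm}\label{moments}
If $m \gg 0$, then there is a nonzero $\delta_0 \in k\dcroc{s_1,\hdots,s_m}$ such that $\delta_0 E_m$ is contained in the submodule generated by $\mu_m(I)$.
\end{lemm}

\begin{proof}
We must show that $\mu_m(I)$ spans $E_m$ over the field of fractions. The torus $T$ acts on $I$ by conjugation. It acts on the summands of $E_m$ by the characters $h \mapsto \prod_i \beta_i(h)^{\tau_i}(s_i)$, which are pairwise distinct, as one sees by setting all the variables but one equal to $0$. The span of $\mu_m(I)$ is therefore a sum of some of these summands. It is enough to show that, for $m \gg 0$, no component of $\mu_m$ vanishes on $I$.

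Let $\mathcal{F}_{\beta,\tau} \subset C(G)$ be the span of the coefficients of the series $v_\beta(xgy)^\tau(s)$, viewed as functions of $g$, for $x,y \in G$. This space contains $1$, because $v_\beta(x_\beta(t^c)g)=v_\beta(g)+t^c$.

It also separates points. Indeed, consider the $h \in \GG(\overline{F})$ such that $v_\beta(xhy)=v_\beta(xy)$ as rational functions of $(x,y)$. They form a proper normal subgroup of $\GG(\overline{F})$, which is therefore central and meets $G$ trivially. If $g$ and $g'$ are not separated by $\mathcal{F}_{\beta,\tau}$, then $g^{-1}g'$ belongs to this subgroup because $G$ is Zariski dense, so $g=g'$.

Fix a nonzero $w \in I$. Since $\mathcal{F}_{\beta,\tau}$ generates the algebra $C(G)$, there is an $m_{\beta,\tau} \geq 1$ such that $w$ is nonzero on some product of $m_{\beta,\tau}$ elements of $\mathcal{F}_{\beta,\tau}$. Take $m \geq \sum_{\beta,\tau} m_{\beta,\tau}$, and suppose that the component of index $(\beta_i,\tau_i)_i$ vanishes on $xwy$ for all $x,y \in G$. By corollary \ref{indep}, $w$ kills every product $f_1 \cdots f_m$ with $f_i \in \mathcal{F}_{\beta_i,\tau_i}$. Some pair $(\beta,\tau)$ occurs at least $m_{\beta,\tau}$ times in the list. Taking the remaining $f_i$ equal to $1$ gives a contradiction.
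\end{proof}

\subsection{Functions on $G/N$}\label{gmodn}

Give weight $1$ to the $\Fp$-coordinates of $V$ and weight $2$ to those of $Z$. Let $\mathcal{P}_m \subset C(N^-)$ be the span of the monomials of weight $\leq m$. The graded algebra $\gr \mathcal{P}$ is the polynomial algebra on these coordinates modulo their $p$-th powers.

For $a \in V$ and $b \in Z$, left translation by $(a,0)$ or by $(0,b)$, minus the identity, induces a derivation $X_a$ of degree $-1$ or $Y_b$ of degree $-2$ on $\gr \mathcal{P}$. These derivations are additive in $a$ and $b$, the $Y_b$ commute with all of them, and
\[ X_a^p=Y_b^p=0, \qquad [X_a,X_{a'}]=-2Y_{\omega(a,a')}. \]
Any nonzero element of $\gr_m \mathcal{P}$ is sent to a nonzero constant by some monomial of weight $m$ in the $X_a$ and $Y_b$. To see this, first remove the coordinates of $Z$ using the $Y_b$. The $X_a$ then act as partial derivatives.

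Let $W=\CC^N$, which we view as a space of functions on $N^- \times L$. Let $W_m=W \cap (\mathcal{P}_m \otimes C(L))$, so that $W_m/W_{m-1} \subset \gr_m \mathcal{P} \otimes C(L)$. Let
\[ S_m=\{ \Phi \in \gr_m \mathcal{P} : \Phi \otimes 1 \in W_m/W_{m-1} \}, \qquad S=\oplus_m S_m. \]
The space $S$ is stable under the $X_a$ and the $Y_b$. The pro-$p$ group $L$ acts smoothly on $W_m/W_{m-1}$ by right translation, and its invariants are $S_m \otimes 1$. Hence $S_m=0$ implies $W_m=W_{m-1}$.

If $\Phi \in S_m$, let $\Phi_V$ be the symbol in degree $m$ of the function $v \mapsto \Phi(v,0)$. It does not depend on the choice of a lift of $\Phi$ to $\mathcal{P}_m$.

\begin{lemm}\label{relation}
If $m \gg 0$, then there is a nonzero $\delta \in k\dcroc{s_1,\hdots,s_m}$ such that $\delta\, \Phi_V=0$ for all $\Phi \in S_m$.
\end{lemm}

\begin{proof}
Let $f \in W_m$ lift $\Phi \otimes 1$. For $g \in G$, the function $u \mapsto f(h_u g h_u^{-1})$ has degree $\leq m$ on $1+t^c\Fp\dcroc{t}$. Its symbol $\Theta_g$ in degree $m$ depends only on $\Phi$ and $g$. We view $\Theta_g$ as a linear form on $(s_1\cdots s_m)^c\,\Fp[s_1,\hdots,s_m]$, by sending $s^n$ to $\Theta_g(t^{n_1},\hdots,t^{n_m})$. For each $Q$ in this space, the function $g \mapsto \Theta_g(Q)$ is a linear combination of conjugates of $f$, so it belongs to $\CC$.

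The symbol of a product is the sum of the products of the symbols of the factors, over all ways of distributing the arguments among them. If $\ell$ is a coordinate of $Z$, then the symbol of $u \mapsto \ell(u^2z)$ is $(u_i,u_j) \mapsto \ell(2u_iu_jz)$, and this kills the multiples of $s_i-s_j$. Let
\[ \delta_1=(s_1\cdots s_m)^c \prod_{i<j}(s_i-s_j). \]
If $\delta_1$ divides $Q$, then the monomials of $\Phi$ that involve $Z$ do not contribute to $\Theta_g(Q)$, and we get
\[ \Theta_g(Q)=(Q\,\Phi_V)(v(g),\hdots,v(g)). \]
Integrating against $w \in I$ shows that $\Phi_V$, extended to a linear form on $E_m$, kills $Q\,\mu_m(w)$. By linearity and continuity, this holds for all $Q \in \delta_1 k\dcroc{s_1,\hdots,s_m}$. By lemma \ref{moments}, we can take $\delta=\delta_0\delta_1$.
\end{proof}

\begin{prop}\label{wbounded}
There exists $M$ such that $W=W_M$.
\end{prop}

\begin{proof}
If $\Phi \in S_m$ and $a_1,\hdots,a_m \in V_\beta$, then $\Phi_V(a_1,\hdots,a_m)=X_{a_1}\cdots X_{a_m}\Phi$, because $V_\beta \times \{0\}$ is a subgroup of $N^-$. The restrictions of the $\Phi_V$ to $V_\beta$ therefore form a family that is stable under contraction. Let $\varepsilon : S \to k$ be the projection to degree $0$. By lemmas \ref{relation} and \ref{bound}, there is an $n$ such that
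\begin{equation}\label{eps}
\varepsilon \circ X_{a_1}\cdots X_{a_n}=0 \quad\text{on $S$, for all $\beta \in \Psi$ and $a_1,\hdots,a_n \in V_\beta$.}
\end{equation}

We first show that a product $\Pi$ of $2n$ operators $X_a$ with $a \in V_\beta$ is zero on $S$. It is enough to check that $\varepsilon \circ D \Pi=0$ for every monomial $D$ in the $X_a$ and $Y_b$. This is clear for $\SL_2$, where all the operators commute. Otherwise, let $\gamma=-\theta-\beta$. After reordering, we may assume that $D=D_1D_2$, where $D_1$ is a product of $i$ operators coming from $V_\gamma$ and $D_2$ commutes with $\Pi$. If $i \geq n$, then $\varepsilon \circ D_1=0$ by (\ref{eps}). If $i<n$, move $D_1$ to the right of $\Pi$. Each resulting term begins with at least $2n-i$ operators coming from $V_\beta$, so (\ref{eps}) applies again.

We now bound the products of the $Y_b$, when $Z \neq 0$. Choose $\beta$ and $\gamma$ with $\omega(V_\beta,V_\gamma) \neq 0$. Take the successive commutators of the relation $X_{a_1}\cdots X_{a_{2n}}=0$, where $a_i \in V_\beta$, with $X_{b_1},\hdots,X_{b_{2n}}$, where $b_j=t^{c+j} \in V_\gamma$. This gives
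\[ \sum_{\sigma \in \mathfrak{S}_{2n}} \prod_{i=1}^{2n} Y_{\omega(a_i,b_{\sigma(i)})}=0 \quad \text{on $S$.} \]
Consider the symbols $(z_1,\hdots,z_j) \mapsto \ell(Y_{z_1}\cdots Y_{z_j}\Phi)$ on $Z$, where $\Phi \in S$ and $\ell$ is a linear form on $S$. This family is stable under contraction. Its members of degree $2n$ are killed by the nonzero polynomial $\sum_\sigma \prod_i s_i^{c+\sigma(i)}$. By lemma \ref{bound}, all sufficiently long products of the $Y_b$ vanish on $S$.

Every monomial in the $X_a$ and $Y_b$ is a linear combination of monomials of the same weight in which the operators are grouped by root. All monomials of sufficiently large weight therefore vanish on $S$, and so $S_m=0$ for $m \gg 0$.
\end{proof}

Let $\CC' \subset C(G)$ be a subspace stable under left translations. We say that $\rho \in k[\Gamma]$ \emph{kills} $\CC'$ if $\sum_a \rho_a f(\theta^\vee(a)g)=0$ for all $f \in \CC'$ and $g \in G$. Applying this to the left translates of $f$ and evaluating at $1$, we then also have
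\begin{equation}\label{right}
\sum_a \rho_a f(g\,\theta^\vee(a))=0 \quad\text{for all $f \in \CC'$ and $g \in G$.}
\end{equation}

\begin{prop}\label{wtorsion}
Some nonzero element of $k[\Gamma]$ kills $W$.
\end{prop}

\begin{proof}
The space $W_0$ consists of the left $N^-$-invariant elements of $W$, and we view it as a subspace of $C(L)$. If $f \in W_0$ and $l \in L$, then (\ref{rankone}) gives
\[ f(x_\theta(t^c)\,x_{-\theta}(x)\,l)=f(\theta^\vee(1+t^cx)\,l) \qquad (x \in t^c\OO). \]
The left translate of $f$ by $x_\theta(t^c)$ belongs to $W=W_M$. Hence $a \mapsto f(\theta^\vee(a)l)$ has degree $\leq M$ on $1+t^{2c}\OO$.

The monomials of weight $m$ in the $X_a$ and $Y_b$ map $W_m/W_{m-1}$ to $W_0$, and they separate the elements of $\gr_m \mathcal{P}$. It follows that $W_m/W_{m-1} \subset \gr_m \mathcal{P} \otimes W_0$. Left translation by $\theta^\vee(a)$ acts on this tensor product factor by factor. Its matrix coefficients have degree $\leq 2m$ in $a^{-1}$ on the first factor, and degree $\leq M$ in $a$ on the second. By lemma \ref{trdeg}, there is a nonzero $\rho$ that acts as zero on $W_m/W_{m-1}$ for all $m \leq M$. Then $\rho^{M+1}$ kills $W$.
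\end{proof}

\subsection{From $G/N$ to $G$}\label{descent}

\begin{lemm}\label{step}
Let $N_1 \subset N_2$ be closed subgroups of $G$ normalized by $\theta^\vee(\Gamma)$, with $N_1$ normal in $N_2$. Assume that $A=N_2/N_1$ is a free $\Fp\dcroc{t}$-module of finite rank, on which $\theta^\vee(a)$ acts by $a^e$ for some $e \neq 0$. If a nonzero $\rho \in k[\Gamma]$ kills $\CC^{N_2}$, then there exists $M$ such that:
\begin{enumerate}
\item every product of $M+1$ right difference operators $\Delta_x$, with $x \in A$, vanishes on $\CC^{N_1}$;
\item $\rho^{M+1}$ kills $\CC^{N_1}$.
\end{enumerate}
\end{lemm}

\begin{proof}
Let $\CC_m \subset \CC^{N_1}$ be the subspace killed by all products of $m+1$ operators $\Delta_x$. These subspaces are stable under left translations, and their union is $\CC^{N_1}$. The maps $\Delta_{x_1}\cdots\Delta_{x_m}$ embed $\CC_m/\CC_{m-1}$ in a product of copies of $\CC^{N_2}$, and they commute with left translations. Hence $\rho^{m+1}$ kills $\CC_m$. It remains to show that $\CC_m=\CC_{m-1}$ for $m \gg 0$.

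Let $\Sy_m$ be the space of left $G$-invariants of $\CC_m/\CC_{m-1}$. Since $G$ is a pro-$p$ group, $\Sy_m$ is nonzero if $\CC_m \neq \CC_{m-1}$. If $f$ represents an element of $\Sy_m$, then $\Delta_{x_1}\cdots\Delta_{x_m}f$ is a constant $\Phi(x_1,\hdots,x_m)$. In this way $(\Sy_m)_m$ becomes a family of symbols that is stable under contraction.

The right translate of $f$ by $\theta^\vee(a)$ has symbol $\Phi(a^{-e}x_1,\hdots,a^{-e}x_m)$. By (\ref{right}), the space $\Sy_m$ is therefore killed by
\[ \Big(\sum_a \rho_a\, a(s_1)^{-e}\cdots a(s_m)^{-e}\Big)^{m+1}. \]
This series is nonzero for $m \gg 0$ by lemma \ref{dense}, and lemma \ref{bound} finishes the proof.
\end{proof}

\begin{prop}\label{congr}
Theorem A holds for $H=G$.
\end{prop}

\begin{proof}
By proposition \ref{wtorsion}, we can apply lemma \ref{step} to $U_\theta \subset N$ with $e=1$, and then to $\{1\} \subset U_\theta$ with $e=2$. Let $M_1$ and $M_2$ be the resulting integers.

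Since $U_\theta$ is central in $N$, the filtration of $\CC$ by the degree along $U_\theta$ is stable under right translation by $N$. It has at most $M_2+1$ nonzero graded pieces, and each of them embeds $N$-equivariantly in a product of copies of $\CC^{U_\theta}$. Every product of $(M_1+1)(M_2+1)$ elements $x-1$ with $x \in N$ therefore acts as zero on $\CC$. Such a product belongs to $\CC^\perp$, which is $I$ because $I$ is closed.

This proves the assertion for the roots $\alpha$ with $\langle\alpha,\theta^\vee\rangle>0$. The long root $\theta$ was arbitrary. Since the long roots span the root space, every root $\alpha$ satisfies this inequality for some $\theta$.
\end{proof}

To pass to a general $H$, we use the minimal support argument from the theory of crossed products \cite{MP}.

\begin{lemm}\label{meet}
Let $H$ be as in theorem A and let $H'$ be an open normal subgroup of $H$. Every nonzero ideal $J$ of $k\dcroc{H}$ has nonzero intersection with $k\dcroc{H'}$.
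\end{lemm}

\begin{proof}
Take a nonzero $w \in J$ supported on as few cosets of $H'$ as possible. After a translation, its component $w_1$ on $H'$ is nonzero. If $x \in H'$, then $w_1xw-wxw_1 \in J$ is supported on fewer cosets, so it is zero. If $w_2$ is the component of $w$ on another coset, we get $w_1xw_2=w_2xw_1$. In other words, the measure $\nu=w_1 \otimes w_2-w_2 \otimes w_1$ on $H \times H$ has zero direct image under $(a,b) \mapsto axb$.

Choose $c$ with $G_c \subset H'$, and a faithful matrix representation of $\GG$. After multiplication by a fixed power of $t$, the entries of $axb$ are analytic families on $H \times H$ with parameter $x \in G_c$. By corollary \ref{indep}, $\nu$ kills the algebra generated by $1$ and the Taylor coefficients of all these entries, for all $x \in G_c$.

This algebra separates points. Indeed, if $axb=a'xb'$ for all $x \in G_c$, then $a'^{-1}a$ is central by Zariski density, so $a=a'$ and $b=b'$. Hence $\nu=0$. Since $w_1 \otimes w_2$ and $w_2 \otimes w_1$ have disjoint supports, $w_2=0$. Therefore $w=w_1$.
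\end{proof}

\begin{theo}\label{main}
If $H$ is a compact open subgroup of $\GG(F)$ that meets the center trivially, then every nonzero closed ideal of $k\dcroc{H}$ contains a power of the augmentation ideal of $H \cap \mathbf{U}_\alpha(F)$, for every root $\alpha$.
\end{theo}

\begin{proof}
Choose $c$ with $G_c \subset H$. By lemma \ref{meet}, the ideal has nonzero intersection with $k\dcroc{G_c}$, and proposition \ref{congr} applies to this intersection. The group $H \cap \mathbf{U}_\alpha(F)$ is abelian of exponent $p$ and contains $G_c \cap \mathbf{U}_\alpha(F)$ with finite index. A power of the augmentation ideal of the former therefore lies in the ideal generated by the augmentation ideal of the latter.
\end{proof}

\begin{coro}\label{faithful}
The ring $k\dcroc{H}$ is prime. It acts faithfully on every smooth representation $\pi$ of $\GG(F)$ on which $\GG(F)$ acts nontrivially.
\end{coro}

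\begin{proof}
If two nonzero ideals had zero product, so would their closures. By theorem \ref{main}, all long enough products $(x_1-1)\cdots(x_n-1)$ with $x_i \in H \cap \mathbf{U}_\alpha(F)$ would then vanish. This is false when the $x_i$ are linearly independent over $\Fp$.

The annihilator of $\pi$ is a closed ideal. If it is nonzero, then for some $M$ all products of $M$ elements $x-1$ with $x \in H \cap \mathbf{U}_\alpha(F)$ kill $\pi$. Conjugating by $\mathbf{T}(F)$ gives the same statement for $x \in \mathbf{U}_\alpha(F)$.

By a theorem of Tits, proved in \cite{Pr}, every proper open subgroup of $\GG(F)$ is bounded. A smooth vector fixed by $\mathbf{U}_\alpha(F)$ is therefore fixed by $\GG(F)$. Define $\pi_0=0$ and $\pi_{j+1}/\pi_j=(\pi/\pi_j)^{\GG(F)}$. By induction on $j$, the products of $M-j$ elements $x-1$ map $\pi$ to $\pi_j$, so $\pi=\pi_M$. The perfect group $\GG(F)$ then acts through a nilpotent quotient, hence trivially.
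\end{proof}

\section{The closed prime ideals}

In this chapter we attach a highest weight to each nonzero closed prime of $\Lambda$, and we determine which weights occur.

\subsection{Polynomial characters of the torus}\label{polchar}

Since $\GG$ is simply connected, $T$ is the product of the groups $\alpha^\vee(1+t^c\OO)$ over the simple roots $\alpha$, and the fundamental weights $\varpi_\alpha$ are the projections. Let $T'=\prod_\alpha \alpha^\vee(1+t^{2c}\OO)$.

\begin{lemm}\label{finite}
The map $\ev_\lambda$ makes $B_m$ a finite $k\dcroc{T'}$-module.
\end{lemm}

\begin{proof}
By the topological Nakayama lemma, it is enough to show that the augmentation ideal of $T'$ generates an ideal of finite codimension in $B_m$. If it does not, choose a one-dimensional quotient domain of the fibre and normalize it. This gives continuous homomorphisms $\sigma_1,\hdots,\sigma_m$ from $\OO$ to a complete discrete valuation ring, such that the $z_i=\sigma_i(t)$ are not all zero and $\prod_i \sigma_i(\lambda_i(h))=1$ for all $h \in T'$.

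Take $h=\alpha^\vee(1+t^n)$ for a suitable $\alpha$. We get a nonempty list of nonzero elements $z_j$ of positive valuation such that $\prod_j (1+z_j^n)=1$ for all $n \geq 2c$. We may replace $p$ copies of an element $z$ by one copy of $z^p$. After doing this as often as possible, the relation becomes $\prod_{j=1}^r (1+z_j^n)^{m_j}=1$, with distinct $z_j$ and $0<m_j<p$.

Let $\eta>0$ be the least of the $\val(z_j)$. Expanding the relation gives $\val(\sum_j m_j z_j^n) \geq 2n\eta$. We use this for $r$ consecutive values of $n$ and invert a Vandermonde matrix. This gives a constant $C$ with $\val(z_j^n) \geq 2n\eta-C$ for all $j$ and all $n \geq 2c$, which is absurd.
\end{proof}

\begin{prop}\label{dominant}
Let $\pp$ be a closed prime of $k\dcroc{T}$ and let $\chi : k\dcroc{T} \to k\dcroc{T}/\pp$ be the projection. If $a \mapsto \chi(\alpha^\vee(a))$ has finite degree on $1+t^{2c}\OO$ for every simple root $\alpha$, then $\pp$ is dominant.
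\end{prop}

\begin{proof}
Let $m_\alpha$ be the exact degree of $\chi_\alpha=\chi \circ \alpha^\vee$ on $1+t^{2c}\OO$, and let $\Phi \neq 0$ be its symbol. The identity $\chi_\alpha(ax)=\chi_\alpha(a)\chi_\alpha(x)$ gives
\[ \Phi(ax_1,\hdots,ax_{m_\alpha})=\chi_\alpha(a)\,\Phi(x_1,\hdots,x_{m_\alpha}). \]
Since $k\dcroc{T}/\pp$ is a domain, $\chi_\alpha$ vanishes on the kernel of the map $k\dcroc{1+t^{2c}\OO} \to B_{m_\alpha}$ given by $a \mapsto a \otimes \cdots \otimes a$.

Let $\lambda$ be the list in which $\varpi_\alpha$ occurs $m_\alpha$ times. Taking the completed tensor product over $\alpha$, we see that $\pp$ contains the kernel of $\ev_\lambda : k\dcroc{T'} \to B_m$. By lemma \ref{finite} and lying over, there is a prime $\qq$ of $B_m$ such that $\pp$ and $\ev_\lambda^{-1}(\qq)$ have the same intersection with $k\dcroc{T'}$. The $p$-th power of every element of $k\dcroc{T}$ lies in $k\dcroc{T'}$, so these two primes are equal.
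\end{proof}

\subsection{Highest weights}\label{highest}

Let $P$ be a nonzero closed prime of $\Lambda$ and let $R=\Lambda/P$. Let $R^+$ be the set of elements of $R$ fixed by left multiplication by $U$, and let $R^-$ be the set of those fixed by right multiplication by $U^-$.

Both $R^+$ and $R^-$ are nonzero. Indeed, $U$ and $U^-$ have normal series whose successive quotients are root subgroups, and the augmentation ideal of a root subgroup is nilpotent in $R$ by proposition \ref{congr}. We can therefore take invariants one step at a time. We also have $TR^+=R^+$ and $R^-T=R^-$, and
\begin{equation}\label{hc}
r^- w\, r^+ = r^- d(w)\, r^+ \qquad (w \in \Lambda,\ r^\pm \in R^\pm).
\end{equation}
Let $\pp(P)=\{ x \in k\dcroc{T} : xR^+=0 \}$. This is a proper closed ideal of $k\dcroc{T}$.

\begin{prop}\label{duflo}
The ideal $\pp=\pp(P)$ is a dominant prime, and $P=P(\pp)$.
\end{prop}

\begin{proof}
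Let $x \in k\dcroc{T}$. If $R^-xR^+=0$, then $R^- \cdot R \cdot xR^+=0$ by (\ref{hc}), and so $xR^+=0$ because $R$ is prime. By symmetry, the three conditions $xR^+=0$, $R^-xR^+=0$ and $R^-x=0$ are equivalent.

If $xy \in \pp$, then $R^-x \cdot R \cdot yR^+=0$ by (\ref{hc}), so $x \in \pp$ or $y \in \pp$. Hence $\pp$ is prime. An element $w \in \Lambda$ lies in $P$ if and only if $R^- \Lambda w \Lambda R^+=0$. By (\ref{hc}), this means that $d(\Lambda w\Lambda) \subset \pp$, so $P=P(\pp)$.

Finally, if $\alpha$ is simple, then (\ref{rankone}) gives $d(x_\alpha(t^c)x_{-\alpha}(x))=\alpha^\vee(1+t^cx)$. By proposition \ref{congr}, the $M$-fold differences in $x$ of $x_\alpha(t^c)x_{-\alpha}(x)$ lie in $P$ for some $M$. Their images under $d$ lie in $\pp$, and proposition \ref{dominant} applies.
\end{proof}

\begin{prop}\label{converse}
If $\pp$ is dominant, then $P(\pp)$ is a nonzero closed prime and $\pp(P(\pp))=\pp$. The ideal $P(\pp)$ is the annihilator of a finite dimensional absolutely irreducible representation of $G$ over an extension field of $k$.
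\end{prop}

\begin{proof}
Write $\pp=\ev_\lambda^{-1}(\qq)$. Let $D=B_m/\qq$, let $\Omega$ be its field of fractions, and let $\sigma_i : \OO \to D$ be the $m$ natural maps. Let $\chi : k\dcroc{T} \to D$ be the map induced by $\ev_\lambda$. Each $\lambda_i(d(g))$ is a matrix coefficient of an algebraic representation of highest weight $\lambda_i$. The function
\[ \phi(g)=\chi(d(g))=\prod_i \sigma_i(\lambda_i(d(g))) \]
is therefore a matrix coefficient of a continuous representation $G \to \operatorname{GL}_r(D)$.

Let $L(\chi)$ be the $\Omega$-span of the right translates of $\phi$. It is finite dimensional. The action of $G$ on it extends to $\Lambda$, because submodules of finite $D$-modules are closed. An element $w$ kills $L(\chi)$ if and only if $\chi(d(xwy))=0$ for all $x,y \in G$. The annihilator of $L(\chi)$ is therefore the closed ideal $P(\pp)$.

Every $f \in L(\chi)$ satisfies $f(u^-hg)=\chi(h)f(g)$ for $u^- \in U^-$ and $h \in T$, so $L(\chi)^U=\Omega\phi$. The group $U$ is nilpotent of $p$-power exponent, so it has a nonzero fixed vector in every nonzero subrepresentation. Hence $L(\chi)$ is irreducible, and the same argument applies over any extension of $\Omega$. By Burnside's theorem, the image of $\Lambda$ spans $\operatorname{End}_\Omega L(\chi)$, which implies that $P(\pp)$ is prime.

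The ideal $P(\pp)$ is nonzero, because the augmentation ideal of $U_\alpha$ acts nilpotently on $L(\chi)$ and is not nilpotent in $\Lambda$. Finally, every nonzero element of $R^+$ maps $L(\chi)$ onto the line $\Omega\phi$, on which $k\dcroc{T}$ acts by $\chi$. Hence $\pp(P(\pp))=\ker \chi=\pp$.
\end{proof}

\begin{theo}\label{primes}
The maps $\pp \mapsto P(\pp)$ and $P \mapsto \pp(P)$ are inverse bijections between the dominant primes of $k\dcroc{T}$ and the nonzero closed primes of $\Lambda$.
\end{theo}

\begin{proof}
This follows from propositions \ref{duflo} and \ref{converse}.
\end{proof}

\begin{coro}\label{nomin}
Every nonzero closed prime of $\Lambda$ strictly contains another one.
\end{coro}

\begin{proof}
Let $\pp$, $D$ and $\chi$ be as in the proof of proposition \ref{converse}. Choose a simple root $\alpha$ and an embedding $\tau$. Let $\pp'$ be the kernel of the map $k\dcroc{T} \to D\dcroc{s}$ given by $h \mapsto \chi(h)\,\varpi_\alpha(h)^\tau(s)$. The ring $D\dcroc{s}$ is a quotient of $B_{m+1}$, so $\pp'$ is dominant. Setting $s=0$ shows that $\pp' \subset \pp$.

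By lemma \ref{finite}, the rings $k\dcroc{T}/\pp$ and $k\dcroc{T}/\pp'$ have Krull dimensions $\dim D$ and $\dim D+1$. Hence $\pp' \neq \pp$, and $P(\pp') \subsetneq P(\pp)$ by theorem \ref{primes}.
\end{proof}

\begin{rema}
We used that $p$ is odd in \S\ref{heis} and \S\ref{gmodn}, and we make no claim for $p=2$. The method also says nothing about anisotropic groups, which have no root subgroups.
\end{rema}

\section*{List of notations}

The main symbols are listed under the paragraph that introduces them.

\begin{itemize}
\item[Introduction:] $\OO$; $F$; $k$; $\GG$; $G=G_c$; $\Lambda$; $U$; $T$; $d$; $B_m$; $\ev_\lambda$; dominant prime; $P(\pp)$;
\item[\S \ref{symb}:] $\Delta_a$; degree; symbol; contraction;
\item[\S \ref{grring}:] $\Gamma$;
\item[\S \ref{separ}:] $a^\tau(s)$; analytic family;
\item[\S \ref{heis}:] $\theta$; $N$; $L$; $\Psi$; $V$; $Z$; $\omega$; $h_u$; $\mu_m$; $E_m$;
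\item[\S \ref{gmodn}:] $\mathcal{P}_m$; $X_a$; $Y_b$; $W$; $S$; $\Phi_V$;
\item[\S \ref{polchar}:] $\varpi_\alpha$; $T'$;
\item[\S \ref{highest}:] $R^\pm$; $\pp(P)$; $L(\chi)$.
\end{itemize}

\end{document}
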